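\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dist}{dist}

\title[Discrete perimeters without submodularity]{Discrete perimeters without submodularity:\\ crystallinity in the plane, isotropy in space}
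\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuous limits of translation invariant discrete perimeters of finite range on $\Z^N$, $N\ge2$, which need not be submodular. For $N=2$ the limit is always crystalline. For $N\ge3$ every anisotropy computable in polynomial time occurs. In particular, the Euclidean perimeter is the exact limit of a discrete perimeter with a fixed finite stencil if and only if $N\ge 3$.

\medskip
\noindent Keywords: anisotropic perimeter, total variation, $\Gamma$-convergence, Wulff shape, tilings.

\smallskip
\noindent 2020 Mathematics Subject Classification: 49Q20, 49J45, 82B24, 37B51.
\end{abstract}
\maketitle

\section{Introduction}

A perimeter discretized on a grid tends to remember the directions of the grid. In image segmentation this produces blocky contours, and in lattice models of crystals it produces polyhedral shapes at zero temperature. The Euclidean perimeter can be approached by enlarging the stencil \cite{BoK} or the period of the coefficients \cite{BrK}, and it can be obtained exactly on isotropic random point sets \cite{ACR,BP2}. For a fixed interaction of finite range on a fixed lattice, the known results go in the opposite direction. Chambolle, Giacomini and Lussardi \cite{CGL} computed the limit of every coercive translation invariant \emph{submodular} energy, and their formula shows that its Wulff shape is a polytope. Chambolle and Kreutz \cite{CK} proved the same for periodic ferromagnetic pair interactions, whose homogenization goes back to \cite{CdlL,BP1}.

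Both results rest on the convexity of the extension of the energy given by the coarea formula. For non-ferromagnetic interactions there are integral representation theorems and asymptotic cell formulas \cite{AG,BC}, but to our knowledge it has not been decided whether the limit must be crystalline. The question is whether crystallinity is forced by the lattice, or only by submodularity. We show that the answer depends on the dimension.

We keep the setting of \cite{CGL} and drop submodularity. Thus $\Sigma\subset\Z^N$ is a finite stencil, $F\colon\{0,1\}^\Sigma\to[0,+\infty)$ vanishes on the two constant patterns and controls the differences between nearest neighbors, and for a union $E$ of cubes of the grid $h\Z^N$ we set
\begin{equation}\label{intro1}
J_h(\chi_E,\Om):=h^{N-1}\sum_{x\in h\Z^N,\ x+h\Sigma\subset\Om}F(\chi_E[x+h\Sigma]).
\end{equation}
We ask which functionals
\begin{equation}\label{intro2}
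\int_{\partial^*E\cap\Om}\varphi(\nu_E)\,d\hn
\end{equation}
are $\Gamma$-limits of \eqref{intro1} as $h\to0$, with $\Sigma$ and $F$ independent of $h$.

In the plane nothing new can happen. We prove that for $N=2$ the limit is crystalline for \emph{every} $F$, and that $\{\varphi\le1\}$ is a polygon whose vertices have rational directions (Theorem \ref{plane}). These are exactly the limits of submodular energies.

In higher dimensions no geometric restriction survives. Our main result (Theorem \ref{main}) states that for $N\ge3$ \emph{every} anisotropy $\varphi$ which is computable in polynomial time arises from some $F$ with rational values. This includes $\varphi(\nu)=|\nu|$. Hence there is a translation invariant spin system of finite range on $\Z^3$ whose Wulff shape at zero temperature is a round ball. As in \cite{CGL}, both results are proved for the discrete total variations associated with \eqref{intro1} by the coarea formula. We also deduce that the theorem of \cite{CK} fails for coercive periodic pair interactions of mixed sign (Corollary \ref{pairs}). Some hypothesis on $\varphi$ is unavoidable, since there are only countably many rational $F$; we do not determine the weakest one. Our stencils are very large, and are not meant for numerical use.

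The planar result is proved with minimizing invariant measures, in the spirit of Mather \cite{Mather}. For $N\ge3$ the interface has dimension at least two, so it can carry a tiling which performs computations. Our tiling knows the slope of the interface, evaluates $\varphi$ there, and spends energy at that rate. It is known that tilings produce complicated convex sets. Chazottes, Gambaudo, Hochman and Ugalde \cite{CGHU} obtain every effective convex set from the pattern frequencies of a two-dimensional shift of finite type, whereas one dimension only gives polytopes; see also \cite{WN}. There the matching rules are hard constraints. In \eqref{intro1} any rule may be broken at a finite price, so we need the gain from breaking rules to be at most \emph{linear} in the number of violations. This requirement is akin to the strict boundary condition of Mi\k{e}kisz \cite{Mie}. We meet it by constructing tiles from which a few real parameters can be read, with an error smaller than any power of $1/r$, on any correct patch of radius $r$. For this we use the fixed point method of Durand, Romashchenko and Shen \cite{DRS} and, as in Kari's tiles \cite{Kari}, the coding of real numbers by differences of integer parts.

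Section \ref{secprel} fixes the notation. In Section \ref{secgen} we reduce the two $\Gamma$-convergence inequalities to statements about invariant measures and flat interfaces. Section \ref{secplane} treats the plane. The tiles are built in Section \ref{sectiles}, and Section \ref{secmain} uses them to prove the main result. Section \ref{secex} contains examples.

\section{Notation and preliminaries}\label{secprel}

Throughout, $N\ge2$ and $\Om\subset\R^N$ is a bounded open set with Lipschitz boundary. We write $\Lambda_r$ for the set of lattice points with all coordinates in $[-r,r]$, in whichever dimension is under discussion. For a function $w$ on a lattice, $\tau_xw:=w(x+\cdot)$. A \emph{configuration} is a map $w\colon\Z^N\to\{0,1\}$, and $\nabla w(x):=(w(x+e_i)-w(x))_{i=1}^N$.

\medskip\noindent
{\bf Anisotropic total variations.}
An \emph{anisotropy} is a convex, positively one-homogeneous function $\varphi\colon\R^N\to[0,+\infty)$ which vanishes only at $0$. It is the support function of its \emph{Wulff shape}
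\[
W_\varphi:=\{\xi\in\R^N:\xi\cdot\nu\le\varphi(\nu)\text{ for all }\nu\},
\]
and it is \emph{crystalline} if $W_\varphi$, or equivalently $\{\varphi\le1\}$, is a polytope. We set
\[
J_\varphi(u,\Om):=\int_\Om\varphi\Big(\frac{Du}{|Du|}\Big)\,d|Du|\qquad\text{for }u\in BV(\Om),
\]
and $J_\varphi(u,\Om):=+\infty$ elsewhere in $L^1(\Om)$. For $u=\chi_E$ this is \eqref{intro2}, with $\nu_E$ the inner normal. We use two standard facts, for which see \cite{AFP}. First, for $u\in BV(\Om)$,
\begin{equation}\label{sup}
J_\varphi(u,\Om)=\sup\sum_j\varphi\Big(\int_\Om\zeta_j\,dDu\Big),
\end{equation}
where the supremum is over finite families of nonnegative $\zeta_j\in C^1_c(\Om)$ with $\sum_j\zeta_j\le1$. Second, by strict approximation and Reshetnyak's continuity theorem, every $u\in BV(\Om)$ is the $L^1(\Om)$ limit of continuous piecewise affine functions $u_n$ on $\R^N$ with $J_\varphi(u_n,\Om)\to J_\varphi(u,\Om)$.

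\medskip\noindent
{\bf Discrete perimeters.}
A \emph{potential} is a function $F\colon\{0,1\}^\Sigma\to[0,+\infty)$, with $\Sigma\subset\Z^N$ finite, such that $F(0)=F(\chi_\Sigma)=0$ and the coercivity assumption of \cite{CGL} holds:
\begin{itemize}
\item[{\bf(A)}] $0,e_1,\dots,e_N\in\Sigma$, and $F(u)\ge c\sum_i|u(e_i)-u(0)|$ for some $c>0$ and all $u$.
\end{itemize}
For a configuration $w$ we write $F(w):=F(w|_\Sigma)$. We extend $F$ to $\R^\Sigma$ by $F(u):=\int_\R F(\chi_{\{u>s\}})\,ds$. Let $V_h(\Om)$ consist of the restrictions to $\Om$ of the functions which are constant on each cube $x+[0,h)^N$, $x\in h\Z^N$. With $u[x+h\Sigma]:=(u(x+hy))_{y\in\Sigma}$, we put
\[
J_h(u,\Om):=h^{N-1}\sum_{x\in h\Z^N,\ x+h\Sigma\subset\Om}F(u[x+h\Sigma])\qquad\text{for }u\in V_h(\Om),
\]
and $J_h(u,\Om):=+\infty$ elsewhere in $L^1(\Om)$. On $V_h(\Om)$ we have the coarea formula
\begin{equation}\label{coarea}
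J_h(u,\Om)=\int_{-\infty}^{+\infty}J_h(\chi_{\{u>s\}},\Om)\,ds.
\end{equation}
When $h$ is given, a configuration $w$ is identified with the function equal to $w(x)$ on $hx+[0,h)^N$.

\begin{definition}
The potential $F$ \emph{generates} the anisotropy $\varphi$ if, for every $\Om$, the functionals $J_h(\cdot,\Om)$ $\Gamma$-converge to $J_\varphi(\cdot,\Om)$ in $L^1(\Om)$ as $h\to0$.
\end{definition}

We refer to \cite{Br} for $\Gamma$-convergence. If $F$ generates $\varphi$, then the set functionals \eqref{intro1} $\Gamma$-converge to \eqref{intro2}. Indeed, by \eqref{coarea} a recovery sequence for $\chi_E$ may be replaced by suitable level sets, as in the second part of \cite[Proposition 3.5]{CGL}.

\medskip\noindent
{\bf Computability.}
A Lipschitz map $f$ from $[-1,1]^d$ to a Euclidean space is \emph{computable in polynomial time} if an algorithm, given $n$ and $p\in2^{-n}\Z^d\cap[-1,1]^d$, returns a dyadic approximation of $f(p)$ with error at most $2^{-n}$, in time polynomial in $n$ (see \cite{Ko}). An anisotropy has this property if its restriction to $[-1,1]^N$ does.

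\section{Invariant measures and flat interfaces}\label{secgen}

Fix a potential $F$. Let $X$ be the set of nonconstant configurations, with the product topology. It is locally compact. A function which depends on finitely many sites and vanishes on the two constant configurations belongs to $C_c(X)$. Let $\cM$ be the set of nonnegative translation invariant Radon measures on $X$; their total mass may be infinite. The energy and the mean normal of $\mu\in\cM$ are
\[
\cE(\mu):=\int_XF(w)\,d\mu,\qquad\nn(\mu):=\int_X\nabla w(0)\,d\mu.
\]
Both are continuous for vague convergence. We record two elementary facts.

\begin{itemize}
\item[(M1)] Every compact set $K\subset X$ is covered by finitely many translates of $\{\nabla w(0)\ne0\}$, so $\mu(K)\le C_K\cE(\mu)$ by {\bf(A)}. Hence the sublevel sets of $\cE$ are vaguely compact, and $\cE(\mu)>0$ for $\mu\neq0$.
\item[(M2)] (Mass transport.) Suppose that each $w\in X$ determines an injective map $S_w$ from a subset of $\Z^N$ to $\Z^N$, in a Borel and translation equivariant way. Then $w\mapsto\tau_{S_w(0)}w$ is injective on its domain. It is piecewise a translation, so it preserves every $\mu\in\cM$.
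\end{itemize}

\begin{proposition}\label{lower}
Let $\varphi$ be an anisotropy such that $\cE(\mu)\ge\varphi(\nn(\mu))$ for all $\mu\in\cM$. If $u_h\to u$ in $L^1(\Om)$, then $\liminf_hJ_h(u_h,\Om)\ge J_\varphi(u,\Om)$.
\end{proposition}

\begin{proof}
Along a subsequence realizing the lower limit, almost every level set of $u_h$ converges to the corresponding level set of $u$. By \eqref{coarea}, the coarea formula for $J_\varphi$ and Fatou's lemma, it is thus enough to consider configurations $w_h\to\chi_E$ for which $J_h(w_h,\Om)$ has a finite limit. By {\bf(A)}, $E$ has finite perimeter in $\Om$.

For $0\le\zeta\in C^1_c(\Om)$ let $\mu_h$ be the restriction to $X$ of $h^{N-1}\sum_x\zeta(hx)\delta_{\tau_xw_h}$. By {\bf(A)} these measures are bounded on each compact set for small $h$, so a subsequence converges vaguely to some $\mu$. Since $\zeta(hx+he_i)-\zeta(hx)=O(h)$, we have $\mu\in\cM$. Summation by parts gives $\nn(\mu)=-\int_E\nabla\zeta\,dx=\int\zeta\,dD\chi_E$. Therefore, along the subsequence,
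\[
\lim_hh^{N-1}\sum_x\zeta(hx)F(\tau_xw_h)=\cE(\mu)\ge\varphi\Big(\int\zeta\,dD\chi_E\Big).
\]
We add these inequalities over a family $(\zeta_j)$ as in \eqref{sup} and take the supremum.
\end{proof}

\begin{definition}
Let $\nu$ be a unit vector. A configuration $w$ is \emph{flat with normal $\nu$ and cost at most $\gamma$} if $w(x)=\chi_{\{x\cdot\nu>0\}}$ whenever $|x\cdot\nu|$ is large enough, and
\[
\limsup_{h\to0}h^{N-1}\sum_{x\in\Z^N,\ hx\in K}F(\tau_xw)\le\gamma\,\hn(K\cap\nu^\perp)\qquad\text{for all compact }K\subset\R^N.
\]
\end{definition}

\begin{proposition}\label{upper}
Let $\varphi$ be an anisotropy, and let $\cN$ be the set of unit vectors $\nu$ which are normals of flat configurations of cost at most $\varphi(\nu)$. Assume that every $q\in\R^N$ can be written as $q=\alpha\nu'+\beta\nu''$ with $\nu',\nu''\in\cN$, $\alpha,\beta\ge0$ and $\varphi(q)=\alpha\varphi(\nu')+\beta\varphi(\nu'')$. Then the $\Gamma$-upper limit $J''$ of $J_h(\cdot,\Om)$ satisfies $J''\le J_\varphi(\cdot,\Om)$.
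\end{proposition}

\begin{proof}
All discrete half-spaces are flat with cost at most some constant $C_F$. Let $g$ be the positively one-homogeneous function equal to $\varphi$ on $\cN$ and to $C_F$ on the rest of the sphere. We claim that
\begin{equation}\label{pa}
J''(u)\le\int_\Om g(\nabla u)\,dx\qquad\text{for continuous piecewise affine }u.
\end{equation}
Take a finite triangulation of a neighborhood of $\overline\Om$ on whose simplices $u$ is affine. Adding a constant, we may assume $u\ge0$ there. Assign each site $x$ with $hx$ in this neighborhood to one simplex containing $hx$.

For a level $s$ which is not attained at a vertex, define a configuration $w^s_h$ as follows. If the simplex $S$ misses $\{u=s\}$, put $w_h^s(x):=\chi_{\{u>s\}}(hx)$ on its sites. Otherwise fix $x_S\in S\cap\{u=s\}$ and let $\nu_S:=\nabla u/|\nabla u|$ on $S$. On the sites of $S$ use a flat configuration with normal $\nu_S$ and cost at most $g(\nu_S)$, translated by a lattice vector nearest to $x_S/h$. Then
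\begin{equation}\label{close}
w_h^s(x)=\chi_{\{u>s\}}(hx)\qquad\text{whenever }|u(hx)-s|\ge Ch.
\end{equation}
Consider a window $x+\Sigma$ on which $w^s_h$ is not constant and which contains sites of two simplices. Then $hx$ lies within $O(h)$ of the intersection of $\{u=s\}$ with the $(N-1)$-dimensional faces, a finite union of $(N-2)$-dimensional polytopes. There are $O(h^{2-N})$ such windows, and so
\[
\limsup_{h\to0}J_h(w^s_h,\Om)\le\psi(s):=\int_{\{u=s\}\cap\overline\Om}g\Big(\frac{\nabla u}{|\nabla u|}\Big)\,d\hn.
\]
We have $\int_0^\infty\psi\,ds=\int_\Om g(\nabla u)\,dx$. Given $n$, we can therefore choose $t\in(0,1)$ such that the levels $s_k:=(k+t)/n$, $k\ge0$, avoid the vertices and $\frac1n\sum_k\psi(s_k)\le\int_\Om g(\nabla u)\,dx$. By \eqref{close} the configurations $w_h^{s_k}$ decrease with $k$ when $h$ is small. Applying \eqref{coarea} to $\frac1n\sum_kw_h^{s_k}$ we obtain
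\[
J''\Big(\frac1n\sum_k\chi_{\{u>s_k\}}\Big)\le\int_\Om g(\nabla u)\,dx.
\]
Since $J''$ is lower semicontinuous, \eqref{pa} follows as $n\to\infty$.

Now, on each simplex $S$ where $\nabla u\ne0$, write $\nabla u=\alpha\nu'+\beta\nu''$ as in the statement and replace $u$ by
\[
u_n(x):=u(x)+\min\Big\{\frac1n\dist\big(n(\alpha\nu'-\beta\nu'')\cdot x,\Z\big),\ \dist(x,\partial S)\Big\}.
\]
The functions $u_n$ are continuous, piecewise affine and equi-Lipschitz, and they converge uniformly to $u$. Up to a vanishing volume, $\nabla u_n$ equals $2\alpha\nu'$ on one half of $S$ and $2\beta\nu''$ on the other. Hence $\int_\Om g(\nabla u_n)\,dx\to J_\varphi(u,\Om)$, and \eqref{pa} gives $J''(u)\le J_\varphi(u,\Om)$. We conclude by density.
\end{proof}

\section{Crystallinity in the plane}\label{secplane}

\begin{theorem}\label{plane}
Let $N=2$. Every potential generates an anisotropy $\varphi$, and $\{\varphi\le1\}$ is a polygon whose vertices are positive multiples of vectors of $\Z^2$.
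\end{theorem}

Fix $F$, and an integer $R\ge1$ with $\Sigma\subset\Lambda_R$. By (M1), the set
\[
\cB:=\{\nn(\mu):\mu\in\cM,\ \cE(\mu)\le1\}
\]
is compact and convex. The counting measures on the orbits of the four coordinate half-planes show that $0$ is an interior point. We let $\varphi$ be the anisotropy with $\{\varphi\le1\}=\cB$. The hypothesis of Proposition \ref{lower} then holds by definition, and it remains to understand the extreme points of $\cB$.

Call $x$ an \emph{up-jump} of $w$ if $w(x+e_2)-w(x)=1$, and a \emph{down-jump} if this difference is $-1$. Let $X^+$ be the invariant set of configurations which, in every column, equal $0$ far below and $1$ far above.

\begin{lemma}\label{conc}
Let $\nu$ be an extreme point of $\cB$ with $\nu\cdot e_2>0$, and let $\mu\in\cM$ satisfy $\nn(\mu)=\cE(\mu)\nu$. Then $\mu$ is concentrated on $X^+$.
\end{lemma}

\begin{proof}
Let $\mu'$ be the restriction of $\mu$ to $X\setminus X^+$. Since $\mu'$ and $\mu-\mu'$ belong to $\cM$, extremality gives $\nn(\mu')=\cE(\mu')\nu$. It is thus enough to show that $\nn(\mu')\cdot e_2\le0$.

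Let $H$ be the set of $w$ for which the origin is the highest jump of its column. The vertical translates of $H$ are disjoint. Hence, for each $k\in\Z$,
\[
\int_H\#\{z\in\Z:\nabla w(k,z)\ne0\}\,d\mu'\le\mu'(\{\nabla w(0)\neq0\})<+\infty.
\]
So, for almost every $w$ in which some column has a highest jump, every column is eventually constant in both directions, and the two limits do not depend on the column. If this highest jump is an up-jump, the upper limit is $1$. The lower limit is then also $1$, because $w\notin X^+$. That column therefore has a lowest jump, which is a down-jump.

Send each up-jump to the next jump above it or, if there is none, to the lowest jump of its column. For $\mu'$-almost every $w$ this is an injection from up-jumps to down-jumps. By (M2),
\[
\nn(\mu')\cdot e_2=\mu'(0\text{ is an up-jump})-\mu'(0\text{ is a down-jump})\le0.\qedhere
\]
\end{proof}

We describe $X^+$ by a countable directed graph. Its vertices are the restrictions of elements of $X^+$ to $2R$ consecutive columns, up to translation. Its arcs are the restrictions to $2R+1$ consecutive columns, up to translation. An arc leads from its first $2R$ columns to its last $2R$ columns.

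No vertex is invariant under a nonzero vertical translation, so consecutive arcs can be glued in exactly one way. Repeating a cycle $\gamma$ of length $n$ thus produces a configuration $w_\gamma\in X^+$, which is invariant under some translation $(n,m)\in\Z^2$. We set
\[
\mu_\gamma:=\sum_{k=0}^{n-1}\sum_{z\in\Z}\delta_{\tau_{(k,z)}w_\gamma}\in\cM.
\]
Telescoping gives $\nn(\mu_\gamma)=v_\gamma:=(-m,n)$. By periodicity, $w_\gamma$ is flat with normal $v_\gamma/|v_\gamma|$ and cost at most $\cE(\mu_\gamma)/|v_\gamma|$. A cycle is \emph{simple} if it visits no vertex twice.

\begin{lemma}\label{cycle}
If $\nu$ is an extreme point of $\cB$ with $\nu\cdot e_2>0$, then $\nu=v_\gamma/\cE(\mu_\gamma)$ for a simple cycle $\gamma$.
\end{lemma}

\begin{proof}
Choose $\mu\in\cM$ with $\nn(\mu)=\nu$ and $\cE(\mu)=1$. It is concentrated on $X^+$. Let $X_0^+$ be the set of $w\in X^+$ for which the origin is the lowest jump of its column. This set has finite measure, and its vertical translates partition $X^+$. For an arc $a$, let $m(a)$ be the measure of the set of $w\in X^+_0$ whose columns $-R,\dots,R$ form $a$. The sums
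\[
E(a):=\sum_zF(\tau_{(0,z)}w),\qquad v(a):=\sum_z\nabla w(0,z)
\]
depend only on $a$. We have $\cE(\mu)=\sum_am(a)E(a)$ and $\nn(\mu)=\sum_am(a)v(a)$, with absolute convergence. Applying (M2) to the map from the lowest jump of a column to the lowest jump of the next one, we see that $m$ is a circulation: at each vertex the incoming and outgoing masses agree.

Enumerate the simple cycles, and subtract from $m$, in turn, the largest multiple $\lambda_\gamma$ of each one which leaves it nonnegative. The remainder is a circulation of finite total mass whose support contains no cycle. It must vanish. Otherwise, take an arc of its support and the set $U$ of vertices which can be reached, along the support, from the end of that arc. This arc enters $U$ from outside, and no arc of the support leaves $U$, contrary to conservation of mass.

It follows that $1=\sum_\gamma\lambda_\gamma\cE(\mu_\gamma)$ and $\nu=\sum_\gamma\lambda_\gamma v_\gamma$. So $\nu$ is a countable convex combination of the points $v_\gamma/\cE(\mu_\gamma)\in\cB$. Being extreme, it is one of them.
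\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
In this section {\bf(A)} is used only through (M1), so the two lemmas remain valid after a rotation of the lattice by a multiple of $\pi/2$.

Suppose that $\cB$ has infinitely many extreme points. The extreme points of a planar compact convex set form a closed set, so there are distinct extreme points $\nu^j$ converging to an extreme point $\nu$. After a rotation, all of them have positive second component. Let $\gamma_j$ be the simple cycles given by Lemma \ref{cycle}, with $v_{\gamma_j}=(-m_j,n_j)$. The fractions $m_j/n_j$ are distinct and bounded, hence $n_j\to\infty$. The measures $\mu_j:=\mu_{\gamma_j}/n_j$ have energy $1/(\nu^j\cdot e_2)$. A subsequence therefore converges vaguely to some $\mu$ with $\nn(\mu)=\cE(\mu)\nu$, and $\mu$ is concentrated on $X^+$ by Lemma \ref{conc}.

Let $I:=\{-R,\dots,R\}$ and consider the compact open sets
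\begin{align*}
Y&:=\{w: w\text{ is not constant on }I\times\{0,1\}\},\\
Y_\ell&:=\{w\in Y: w(0,-\ell)=0\text{ and }w=1\text{ on }I\times\{\ell,\dots,2\ell\}\}.
\end{align*}
Each $w\in Y\cap X^+$ belongs to $Y_\ell$ for all large $\ell$. Fix $\ell$ with $\mu(Y\setminus Y_\ell)<1/2$. Then $\mu_j(Y\setminus Y_\ell)<1/2$ for large $j$. Hence at least $n_j/2$ of the columns $k\in\{0,\dots,n_j-1\}$ have the following property: every row $z$ which is \emph{active}, meaning that $\tau_{(k,z)}w_{\gamma_j}\in Y$, satisfies $\tau_{(k,z)}w_{\gamma_j}\in Y_\ell$.

Take such a column and let $z$ be its lowest active row. Suppose that there is an active row $z'\ge z+\ell$, and take the lowest one. The definition of $Y_\ell$, applied at $z$, shows that $z'\ge z+2\ell$ and that $w_{\gamma_j}=1$ on $(k+I)\times\{z+\ell,\dots,z'\}$. Applied at $z'$, it gives $w_{\gamma_j}(k,z'-\ell)=0$, a contradiction. So all active rows lie in $[z,z+\ell)$, and the arc centered at the column $k$ belongs to a finite set which depends only on $\ell$ and $R$. But the arcs of a simple cycle are distinct, and $n_j/2\to\infty$. This contradiction shows that $\cB$ is a polygon.

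By Lemma \ref{cycle}, each vertex $\nu$ of $\cB$ has a rational direction, and $\nu/|\nu|$ is the normal of a flat configuration of cost at most $1/|\nu|=\varphi(\nu/|\nu|)$. Since $\varphi$ is linear on the cone spanned by two consecutive vertices, Proposition \ref{upper} applies. Together with Proposition \ref{lower}, it shows that $F$ generates $\varphi$.
\end{proof}

\begin{remark}
Conversely, every polygon as in Theorem \ref{plane} comes from a submodular potential. Indeed, $\varphi$ is determined by its values at integer vectors pointing to the vertices, and it remains an anisotropy when these values are slightly changed. So it is a convex combination of anisotropies with rational Wulff polygons. After scaling, $\varphi(\nu)=\sum_j\lambda_j\max_{y\in P_j}y\cdot\nu$, with $\lambda_j>0$ and lattice polygons $P_j$ containing $\pm e_1,\pm e_2$. The function $\sum_j\lambda_j(\max_{P_j\cap\Z^2}u-u(0))$ is submodular. The average of its translates by $0,e_1,e_2$ satisfies {\bf(A)}, and it generates $\varphi$ because, by \cite[Theorem 4.2]{CGL}, a submodular potential $F$ generates $\nu\mapsto F((\nu\cdot y)_{y\in\Sigma})$.
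\end{remark}

\section{Tilings which know their slope}\label{sectiles}

Let $d\ge2$. A \emph{tile set} is a finite set $T$ together with a relation $\cR\subset T^{d+1}$. For a box $Q\subset\Z^d$, let $Q'$ be the set of $y\in Q$ such that $y+e_i\in Q$ for all $i$. A \emph{tiling} of $Q$ is a map $t\colon Q\to T$ such that
\[
(t(y),t(y+e_1),\dots,t(y+e_d))\in\cR\qquad\text{for all }y\in Q'.
\]
Tilings of $\Z^d$ are defined in the same way. In this section $|\cdot|$ is the maximum norm, $\|\cdot\|$ is the corresponding distance from $\Z^2$, and integer parts are taken componentwise.

\begin{proposition}\label{tiles}
Let $A\colon[-1,1]^d\to\R^{2\times d}$ be Lipschitz and computable in polynomial time. There are a tile set $(T,\cR)$, a map $a\colon T\to\Z^{2\times d}$, and a nonincreasing sequence $(\omega_r)_{r\ge0}$ which decays faster than any power of $r$, with the following properties.
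\begin{itemize}
\item[(a)] For every $p\in[-1,1]^d$ there is a tiling $t$ of $\Z^d$ such that, for all $y$ and $i$,
\[
a(t(y))e_i=\lfloor A(p)(y+e_i)\rfloor-\lfloor A(p)y\rfloor.
\]
\item[(b)] For $r\ge0$ there are functions $P_r(t)\in[-1,1]^d$ and $\Theta_r(t)\in[-1,2]^2$ of a tiling $t$ of $\Lambda_r$ (applied to larger tilings by restriction) such that every tiling $t$ of $\Lambda_{r+1}$ satisfies
\begin{gather}
|\Theta_{r+1}(t)-\Theta_r(t)|\le\omega_r,\label{b1}\\
\big|a(t(0))e_i-A(P_r(t))e_i-\Theta_r(t)+\Theta_r(\tau_{e_i}t)\big|\le\omega_r\qquad(i=1,\dots,d).\label{b2}
\end{gather}
\end{itemize}
\end{proposition}

One should think of $P_r$ as an approximation of $p$, and of $\Theta_r$ as an approximation of the fractional part of $A(p)y$. The self-simulation in Steps 1--3 below is the fixed point construction with variable zoom of \cite{DRS}. We give it in full because we need the estimates (b), which concern finite patches.

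\begin{proof}
\emph{Step 1: the tiles of level $k$.} We use deterministic Turing machines $M$ with one tape, whose cells are numbered $0,1,\dots$, and with input alphabet $\{0,1\}^{d+2}$. An input thus consists of $d+2$ binary strings of the same length. The content of a cell (its symbol, and the state if the head is there) belongs to a finite set $\Gamma_M$. It evolves by a rule $g_M\colon\Gamma_M^3\to\Gamma_M$ applied to the cell and its two neighbors, with a blank to the left of the cell $0$. Three blanks give a blank, and nothing changes once the machine has halted. Let $\langle M\rangle$ be a binary description of $M$ which includes the table of $g_M$.

Let $M$ be any such machine, and let $k_0$ be at least the length of $\langle M\rangle$ and large in terms of $d$. For $k\ge k_0$ set
\[
n_k:=2^k,\qquad m_k:=k^4,\qquad\delta_k:=2^{-k^3},\qquad L_k:=\prod_{k_0\le j<k}n_j,
\]
so that $L_{k_0}=1$ and $L_{k+1}\le2^{k^2}$. A \emph{datum of level $k$} is a pair $(p,\theta)\in[-1,1]^d\times[0,1)^2$ with coordinates in $\delta_k^2\Z$. For such $p$, let $A_k(p)$ be the approximation of $A(p)$, with error at most $\delta_k^2$, returned by a fixed polynomial time algorithm. A \emph{tile of level $k$} consists of
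\begin{itemize}
\item an address $z\in\{0,\dots,n_k-1\}^d$;
\item a datum $D=(p,\theta)$ of level $k$ and a datum $D^+=(p^+,\theta^+)$ of level $k+1$;
\item two vectors of bits $\beta=(\beta_0,\dots,\beta_d)$ and $\beta'=(\beta'_0,\dots,\beta_d')$;
\item a triple $c=(c^-,c^0,c^+)\in\Gamma_M^3$.
\end{itemize}
These fields take $O(k^3)$ bits. We code a tile by writing them one after another, at positions depending only on $d$ and $k$, and padding with zeros to length $m_k$. We also code $(\langle M\rangle,k_0,k)$ by a string $\pi_k$ of length $m_k$.

We now define the relation $\cR_k$ between tiles $s_0,\dots,s_d$ of level $k$. Fields without an argument are those of $s_0$. The direction $i$ is \emph{inner} if $z_i<n_k-1$, and \emph{outer} otherwise. We require the following, for all $i=1,\dots,d$.
\begin{itemize}
\item[(R1)] \emph{Addresses.} $z(s_i)\equiv z+e_i\pmod{n_k}$.
\item[(R2)] \emph{Wires.} If $i$ is inner, then $\beta(s_i)=\beta$ when $i\ne1$, and $\beta'(s_i)=\beta'$ when $i\neq2$. If $z_1=z_2$, then $\beta=\beta'$. If $i$ is outer, then $\beta_0(s_i)=\beta_i$ when $i\ne1$, and $\beta'_0(s_1)=\beta'_1$ when $i=1$.
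\item[(R3)] \emph{Computation.} If $1$ is inner, then $c^-(s_1)=c^0$ and $c^0(s_1)=c^+$. If $1$ is outer, $c^+$ is blank, and if $z_1=0$, $c^-$ is blank. If $2$ is inner, then $c^0(s_2)=g_M(c)$. If $z_2=0$, then $c^0$ holds the symbol $(\pi_{k+1}(z_1),\beta)$ when $z_1<m_{k+1}$ and a blank otherwise, and it holds the head, in its initial state, exactly when $z_1=0$. The cell $c^0$ never holds the rejecting state.
\item[(R4)] \emph{Parent datum.} If $i$ is inner, then $D^+(s_i)=D^+$. If $z_1$ is the position of a bit of the field $D$ in codes of level $k+1$, then $\beta_0$ is the corresponding bit of $D^+$.
\item[(R5)] \emph{Arithmetic.} The following four quantities are at most $\delta_k$:
\[
|p-p^+|,\quad|p(s_i)-p|,\quad\|\theta-\theta^+-L_kA_k(p)z\|,\quad\|\theta(s_i)-\theta-L_kA_k(p)e_i\|.
\]
\end{itemize}

\emph{Step 2: the choice of $M$ and $k_0$.} Consider the following problem. Given $d+2$ strings of the same length, decide whether the first is the code $\pi_k$ of some triple $(\langle M'\rangle,k'_0,k)$ as above, and the others are the codes of tiles in the relation $\cR_k$ built from $M'$ and $k_0'$. This requires only looking up the table of $g_{M'}$, evaluating $A_k$, and arithmetic with polynomially many digits. The machine $M'$ is never run. Hence the problem is decided in polynomial time by a one-tape machine, which depends only on $d$ and $A$. From now on $M$ is this machine.

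Let $C_0$ be a large constant depending only on $d$ and on the Lipschitz constant of $A$, and put $\e_k:=C_02^{k^2}\delta_k$. We fix $k_0$ so large that
\begin{equation}\label{small}
\sum_{k\ge k_0}\e_k\le\frac1{10},
\end{equation}
and that, for all $k\ge k_0$, we have $m_{k+1}\le n_k/2$ and $M$ halts within $n_k/2$ steps on every input of length $m_{k+1}$.

\emph{Step 3: changing level.} Consider a tiling of level $k$ of a box $Q$. By (R1), the addresses define on $Q'$ a grid of cubic \emph{blocks} of side $n_k$. Take a block contained in $Q'$. By (R2), on this block $\beta$ is a function of $z_1$, and $\beta'$ is the same function of $z_2$. The first $m_{k+1}$ values of this function form strings $\kappa_0,\dots,\kappa_d$. By (R3), each $(z_1,z_2)$-slice of the block is the space-time diagram of $M$ on the input $(\pi_{k+1},\kappa_0,\dots,\kappa_d)$. The machine halts within the block and does not reject. So the $\kappa_i$ are the codes of tiles of level $k+1$ in the relation $\cR_{k+1}$.

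We call the tile with code $\kappa_0$ the \emph{parent} of the tiles of the block. By (R4), its datum $D$ is their common datum $D^+$. If the next block in the direction $i$ is also contained in $Q'$, then by (R2) its parent has the code $\kappa_i$. Hence \emph{the parents of the blocks contained in $Q'$ form a tiling of level $k+1$.}

Conversely, take a tiling of level $k+1$ of a box $Q$. For $Z\in Q'$, fill the block $n_kZ+\{0,\dots,n_k-1\}^d$ with the addresses, with wires carrying the codes of the tiles at $Z,Z+e_1,\dots,Z+e_d$ (padded with zeros), with the corresponding computation of $M$, and with $D^+$ equal to the datum $D$ at $Z$. The computation accepts, so (R1)--(R4) hold on the union of these blocks, whatever data $D$ are chosen.

\emph{Step 4: existence of tilings.} Fix $p\in[-1,1]^d$ and $x_*\in\Z^d$. For $y\in\Z^d$, let $D_k(y)$ be the datum of level $k$ obtained by rounding down $p$ and the fractional part of $A(p)(x_*+L_ky)$. Suppose that each site $y=n_kZ+z$ carries the address $z$ and the data $D=D_k(y)$, $D^+=D_{k+1}(Z)$. Then the quantities in (R5) are at most $C_0L_{k+1}\delta_k^2\le\e_k\delta_k\le\delta_k$, so (R5) holds.

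Given $K>k_0$, let $y:=(n_K/2,\dots,n_K/2)$. Put at $y,y+e_1,\dots,y+e_d$ the tiles of level $K$ with these addresses and data, with zero bits and with blank cells. They are in the relation $\cR_K$. Apply the converse part of Step 3 first to this single tuple, and then repeatedly, always with the data $D_k$. We obtain a tiling of level $k_0$, with data $D_{k_0}(y)$, of a cube of side at least $n_{K-1}$. This cube does not depend on $x_*$, and we choose $x_*$ so that its translate by $x_*$ is centered near the origin. Translating the tiling, letting $K\to\infty$ and using compactness, we get a tiling of level $k_0$ of $\Z^d$ whose datum at each $y$ is the rounding of $(p,A(p)y-\lfloor A(p)y\rfloor)$.

Let $T$ be the set of pairs $(s,a)$, where $s$ is a tile of level $k_0$ and $a\in\Z^{2\times d}$ satisfies $|a-A(p(s))|\le2$. Let $\cR$ consist of $\cR_{k_0}$ and the additional rule, for the matrix $a$ attached to $s_0$,
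\begin{equation}\label{rulea}
|ae_i-A(p(s_0))e_i-\theta(s_0)+\theta(s_i)|\le\frac1{10}\qquad(i=1,\dots,d).
\end{equation}
The tiling just constructed satisfies \eqref{rulea} with the matrices prescribed in (a). This proves (a).

\emph{Step 5: reading the parameters.} Let $k=k(r)$ be the largest integer with $3L_k\le r$, or $k_0$ if $r<3$. If a tiling of level $j$ covers the cube of radius $\rho$ about a site, and $(\rho'+1)n_j\le\rho$, then Step 3 gives a tiling of level $j+1$ of the cube of radius $\rho'$ about its parent. Starting from a tiling of $\Lambda_r$, we can iterate this with the radii $3L_k/L_j-2$, $k_0\le j\le k$. Hence the site $y=0$ has an ancestor of each level $j\le k$. This ancestor occupies a cube $x_j+\{0,\dots,L_j-1\}^d$ containing $y$, and has a datum $(p_j,\theta_j)$. Put
\[
\vartheta_j(y):=\theta_j+A_j(p_j)(y-x_j)\in\R^2/\Z^2.
\]
These objects are compatible with restrictions and translations of the tiling.

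Let $j<k$, and let $z$ be the address of the ancestor of level $j$. Then $x_j=x_{j+1}+L_jz$, so
\[
\vartheta_j(y)-\vartheta_{j+1}(y)=\big[\theta_j-\theta_{j+1}-L_jA_j(p_j)z\big]+\big(A_j(p_j)-A_{j+1}(p_{j+1})\big)(y-x_{j+1}).
\]
From (R5) and $|y-x_{j+1}|\le L_{j+1}\le2^{j^2}$ we obtain
\begin{equation}\label{vert}
|A(p_j)-A(p_{j+1})|\le\e_j,\qquad\|\vartheta_j(y)-\vartheta_{j+1}(y)\|\le\e_j.
\end{equation}
By \eqref{small}, $\vartheta_j(y)$ has a unique representative $\tilde\vartheta_j(y)\in\R^2$ within $1/10$ of $\theta(t(y))$, and we have $|\tilde\vartheta_j(y)-\tilde\vartheta_{j+1}(y)|\le\e_j$. We define
\[
P_r(t):=p_{k(r)},\qquad\Theta_r(t):=\tilde\vartheta_{k(r)}(0),\qquad\omega_r:=\e_{k(r)}.
\]
Since $k(r+1)-k(r)\in\{0,1\}$, \eqref{b1} holds. Since $r<3L_{k(r)+1}\le3\cdot2^{k(r)^2}$ and $\e_k=C_02^{k^2-k^3}$, the sequence $\omega_r$ decays faster than any power.

Finally, let $t$ be a tiling of $\Lambda_{r+1}$, so that $e_i$ also has an ancestor of level $k=k(r)$. Put
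\[
q:=A(p_k)e_i+\tilde\vartheta_k(0)-\tilde\vartheta_k(e_i).
\]
If $0$ and $e_i$ have the same ancestor, then $q\equiv(A(p_k)-A_k(p_k))e_i$ modulo $\Z^2$. Otherwise the ancestor of $e_i$ is the next one in the direction $i$. If $(p',\theta')$ is its datum, then
\[
q\equiv(A(p_k)-A_k(p_k))e_i-\big[\theta'-\theta_k-L_kA_k(p_k)e_i\big]-\big(A_k(p')-A_k(p_k)\big)(e_i-x_k-L_ke_i).
\]
The relation $\cR_k$ holds at the ancestor of $0$, because the tiling of level $k$ covers a cube of radius $1$ about it. In both cases we get $\|q\|\le\e_k$, using (R5). On the other hand, \eqref{small}, \eqref{rulea} and \eqref{vert} give $|q-a(t(0))e_i|\le4/10$. So $a(t(0))e_i$ is the integer vector nearest to $q$, and \eqref{b2} follows.
\end{proof}

\section{Discrete approximation of a prescribed total variation}\label{secmain}

We come to our main result.

\begin{theorem}\label{main}
Let $N\ge3$, and let $\varphi$ be an anisotropy on $\R^N$ which is computable in polynomial time. Then $\varphi$ is generated by a potential $F$ with rational values. If $\varphi$ is even, $F$ can be chosen so that $F(\chi_\Sigma-u)=F(u)$.
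\end{theorem}

Square roots are computable in polynomial time. Together with Theorem \ref{plane}, this gives:

\begin{corollary}\label{euclid}
The Euclidean norm on $\R^N$, $N\geq2$, is generated by a potential if and only if $N\ge3$.
\end{corollary}

We first construct $F$. The hypotheses of Propositions \ref{lower} and \ref{upper} are then checked in Subsections \ref{secinf} and \ref{secsup}.

Let $d:=N-1\ge2$. For $j\in\{1,\dots,N\}$, $y\in\R^d$ and $z\in\R$, let $(y,z)_j\in\R^N$ be obtained by inserting $z$ in $y$ as the $j$-th coordinate. For a sign $\sigma=\pm1$ put
\[
f_{j\sigma}(p):=\varphi\big(\sigma(-p,1)_j\big),\qquad p\in[-1,1]^d.
\]
Multiplying $\varphi$ by an integer, we may assume that all these functions are at least $1$. Let $(T_{j\sigma},\cR_{j\sigma})$ be given by Proposition \ref{tiles} for
\[
A(p)=\begin{pmatrix}p_1&p_2&\cdots&p_d\\ f_{j\sigma}(p)&0&\cdots&0\end{pmatrix}.
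\]
We may use one sequence $\omega_r$ for all $j$ and $\sigma$. For a tile $s$, let $\alpha(s)\in\Z^d$ be the first row of $a(s)$, and let $b(s)$ be the first entry of its second row. We discard the tiles with $b(s)<1$. They do not occur in the tilings of Proposition \ref{tiles}(a), so both (a) and (b) remain true.

A \emph{label} is a triple $\ell=(j,\sigma,s)$ with $s\in T_{j\sigma}$. We write
\[
b(\ell):=b(s),\qquad v(\ell):=\sigma(-\alpha(s),1)_j.
\]
For each sign $\sigma$, number the labels of that sign by distinct positive integers $|\ell|$. Let $B:=2+\max|\ell|$ and $I_\ell:=\{0,e_1,\dots,(|\ell|-1)e_1\}\subset\Z^N$. We say that the site $x$ is \emph{marked with the label} $\ell$ in the configuration $w$ if $x+I_\ell$ is a connected component, for nearest neighbor adjacency, of $\{w=0\}$ (when $\sigma=1$) or of $\{w=1\}$ (when $\sigma=-1$). This depends only on the values of $w$ in $x+\Lambda_B$, and a site has at most one label, denoted by $\ell(x)$. For a site with label $(j,\sigma,s)$ we put
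\[
S_ix:=x+B\,(e_i,\alpha_i(s))_j,\qquad i=1,\dots,d.
\]

For each $j$, $\sigma$ and $p\in[-1,1]^d$, fix a tiling $t$ by $T_{j\sigma}$ as in Proposition \ref{tiles}(a). Take the union of the cubes
\[
B(y,z)_j+\{0,\dots,B-1\}^N,\qquad y\in\Z^d,\quad z\in\Z,\quad z\ge\lfloor p\cdot y\rfloor,
\]
and remove from it the segments
\[
x(y)+I_{(j,\sigma,t(y))},\qquad x(y):=B(y,\lfloor p\cdot y\rfloor)_j+(1,\dots,1).
\]
Each segment lies strictly inside the lowest cube of a column. Let $w_{j\sigma p}$ be the characteristic function of the resulting set if $\sigma=1$, and of its complement if $\sigma=-1$. All sites outside the segments belong to infinite components of their phase. So the marked sites of $w_{j\sigma p}$ are exactly the $x(y)$, with labels $(j,\sigma,t(y))$, and $S_ix(y)=x(y+e_i)$.

The \emph{model configurations} are the translates of the $w_{j\sigma p}$ and the two constants. At every site $x$ of a model configuration the following two properties hold.
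\begin{itemize}
\item[(P1)] If $x$ has the label $(j,\sigma,s)$, then the sites $S_ix$ have labels $(j,\sigma,s_i)$ with $(s,s_1,\dots,s_d)\in\cR_{j\sigma}$. Moreover, exactly one marked site $S_i^{-1}x$ is sent to $x$ by $S_i$, its label has the same $j$ and $\sigma$, and any two of the maps $S_i^{\pm1}$ can be composed and commute at $x$.
\item[(P2)] $\nabla w(x)=\sum_{x'\text{ marked}}g_{\ell(x')}(x-x')$, where $g_\ell\colon\Z^N\to\Z^N$ are fixed finitely supported functions with $\sum_xg_\ell(x)=B^dv(\ell)$.
\end{itemize}
The first is clear. For the second, let $\sigma=1$ and attribute to $x(y)$ three groups of bonds on which $w$ jumps. The bonds across the bottom face of its cube contribute $B^d(0,1)_j$ to the sum of $\nabla w$. The bonds across the wall between the columns $y$ and $y+e_i$ contribute $-B^d\alpha_i(t(y))\,(e_i,0)_j$, for each $i$. The bonds around its segment contribute $0$. Every jump is attributed exactly once, and the position of these bonds relative to $x(y)$ depends only on the label. For $\sigma=-1$ all signs are reversed.

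Both properties concern a bounded neighborhood of $x$. Fix $R\ge B$ so large that all $g_\ell$ are supported in $\Lambda_R$ and that, for an arbitrary configuration, the validity of (P1) and (P2) at $x$ depends only on the values in $x+\Lambda_R$. Call $x$ a \emph{defect} of $w$ if $w$ agrees with no model configuration on $x+\Lambda_R$. Thus \emph{in any configuration, {\rm(P1)} and {\rm(P2)} hold at every site which is not a defect.}

Let $\cD$ be the set of configurations for which the origin is a defect, and $\cG$ the set of those for which it is marked. Both are compact open subsets of $X$. On $\cG$ we write $b$ and $v$ for $b(\ell(0))$ and $v(\ell(0))$. For an integer $K\ge1$, to be chosen below, we define
\begin{equation}\label{defF}
F_0:=K\chi_\cD+B^d\,b\,\chi_\cG,\qquad F(w):=\frac1{\#\Lambda_R}\sum_{x\in\Lambda_R}F_0(\tau_xw).
\end{equation}
The function $F$ is nonnegative and rational, depends only on the sites of $\Sigma:=\Lambda_{2R}$, and vanishes on the constants. If $\nabla w(0)\ne0$, then either the origin is a defect or, by (P2), $\Lambda_R$ contains a marked site. In both cases $F(w)\ge1/\#\Lambda_R$. So {\bf(A)} holds, and $F$ is a potential. If $\varphi$ is even, we make the same choices for the two signs, and then $F$ is invariant under the exchange of $0$ and $1$.

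\subsection{$\Gamma$-lim\,inf inequality}\label{secinf}
Let $\mu\in\cM$ and $\xi\in W_\varphi$. Below, $C$ denotes constants which do not depend on $\mu$, $\xi$, $K$, or on the auxiliary integer $r_0\ge1$. By invariance,
\begin{equation}\label{energy}
\cE(\mu)=K\mu(\cD)+B^d\int_\cG b\,d\mu.
\end{equation}
The difference between the two sides of (P2) at $x=0$ is bounded, and it vanishes outside $\cD$. Integrating it and using invariance again, we get
\begin{equation}\label{flux}
\Big|\nn(\mu)-B^d\int_\cG v\,d\mu\Big|\le C\mu(\cD).
\end{equation}
The main estimate says that each defect can save only a bounded amount of energy.

\begin{lemma}\label{calib}
We have $\displaystyle\int_\cG(b-\xi\cdot v)\,d\mu\ge-C\mu(\cD)$.
\end{lemma}

\begin{proof}
Let $\rho$ be an integer such that $S_ix-x\in\Lambda_\rho$ for all labels and all $i$. For $w\in\cG$, let $r(w)$ be the largest $r\in\{0,\dots,r_0\}$ such that $\Lambda_{d\rho(r+2)}$ contains no defect, and let $r(w):=-1$ if there is no such $r$. If $r(w)=r<r_0$, there is a defect in $\Lambda_{d\rho(r+3)}$. By invariance,
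\begin{equation}\label{count}
\mu(\{w\in\cG:r(w)=r\})\le C(r+3)^N\mu(\cD)\qquad(-1\le r<r_0).
\end{equation}

Suppose that $r=r(w)\ge0$, and let $(j,\sigma,s)$ be the label of the origin. By (P1), the sites $S^y0:=S_1^{y_1}\cdots S_d^{y_d}0$ are well defined and marked for $y\in\Lambda_{r+1}\subset\Z^d$, and they do not depend on the order in which the maps are applied. Their labels have the form $(j,\sigma,t_w(y))$, where $t_w$ is a tiling of $\Lambda_{r+1}$ by $T_{j\sigma}$. We set
\[
P(w):=P_r(t_w),\qquad\Theta(w)=(\Theta^1(w),\Theta^2(w)):=\Theta_r(t_w).
\]
If $r(w)=-1$ we set $\Theta(w):=0$.

Let $\cG':=\{w\in\cG:r(w)\ge1\}$. By \eqref{count}, $\mu(\cG\setminus\cG')\le C\mu(\cD)$. For $w\in\cG'$ put $\hat S_iw:=\tau_{S_i0}w\in\cG$. By (P1), $S_i$ is injective on the set of marked sites whose image is marked and is not a defect. So (M2) shows that $\hat S_i\colon\cG'\to\cG$ is injective and preserves $\mu$. In particular $\mu(\cG\setminus\hat S_i\cG')=\mu(\cG\setminus\cG')$, and every bounded Borel function $G$ on $\cG$ satisfies
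\begin{equation}\label{telescope}
\Big|\int_{\cG'}(G-G\circ\hat S_i)\,d\mu\Big|=\Big|\int_{\cG'}G\,d\mu-\int_{\hat S_i\cG'}G\,d\mu\Big|\le C\sup|G|\;\mu(\cD).
\end{equation}

Let $w\in\cG'$ and $r=r(w)$. Then $|r(\hat S_iw)-r|\le1$, and $t_{\hat S_iw}=\tau_{e_i}t_w$ on $\Lambda_r$. By \eqref{b1}, $\Theta(\hat S_iw)$ differs from $\Theta_r(\tau_{e_i}t_w)$ by at most $\omega_{r-1}$ in each component. The two rows of \eqref{b2} therefore give
\begin{align*}
\big|\alpha_i(s)-P(w)\cdot e_i-\Theta^1(w)+\Theta^1(\hat S_iw)\big|&\le2\omega_{r-1}\qquad(i=1,\dots,d),\\
\big|b(s)-f_{j\sigma}(P(w))-\Theta^2(w)+\Theta^2(\hat S_1w)\big|&\le2\omega_{r-1}.
\end{align*}
Define on $\cG$ the bounded functions
\[
G_1:=\sigma\,\xi\cdot(e_1,0)_j\,\Theta^1+\Theta^2,\qquad G_i:=\sigma\,\xi\cdot(e_i,0)_j\,\Theta^1\quad(i\ge2),
\]
where $j$ and $\sigma$ are read from the label of the origin. These two indices are the same for $w$ and $\hat S_iw$. Since $v=\sigma(-\alpha(s),1)_j$, we obtain on $\cG'$
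\[
b-\xi\cdot v\ \ge\ \Big[f_{j\sigma}(P)-\xi\cdot\sigma(-P,1)_j\Big]+\sum_{i=1}^d(G_i-G_i\circ\hat S_i)-C\omega_{r(w)-1}.
\]
The bracket is nonnegative because $\xi\in W_\varphi$. We integrate over $\cG'$, use \eqref{count} and \eqref{telescope}, and bound $|b-\xi\cdot v|$ by a constant on $\cG\setminus\cG'$. This gives
\[
\int_\cG(b-\xi\cdot v)\,d\mu\ge-C\mu(\cD)\Big(1+\sum_{r\ge1}(r+3)^N\omega_{r-1}\Big)-C\omega_{r_0-1}\,\mu(\cG).
\]
The series converges and $\mu(\cG)$ is finite, so it remains to let $r_0\to\infty$.
\end{proof}

By \eqref{energy}, \eqref{flux} and Lemma \ref{calib},
\[
\cE(\mu)\ge\xi\cdot\nn(\mu)+(K-C)\mu(\cD).
\]
Since $C$ does not depend on $K$, we can now fix $K\ge C$. Taking the supremum over $\xi\in W_\varphi$ gives $\cE(\mu)\ge\varphi(\nn(\mu))$ for all $\mu\in\cM$. Proposition \ref{lower} yields the $\Gamma$-lim\,inf inequality.

\subsection{$\Gamma$-lim\,sup inequality}\label{secsup}
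Let $\nu$ be a unit vector. Choosing $j$ with $|\nu_j|$ maximal, we can write
\[
\nu=\frac{\sigma(-p,1)_j}{\sqrt{1+|p|^2}}\qquad\text{with }p\in[-1,1]^d.
\]
The configuration $w:=w_{j\sigma p}$ equals $\chi_{\{x\cdot\nu>0\}}$ outside a slab, and it has no defects. Hence $F_0(\tau_xw)$ equals $B^db(t(y))$ at $x=x(y)$ and vanishes elsewhere. The point $x(y)$ lies at bounded distance from $B(y,p\cdot y)_j\in\nu^\perp$, and
\[
b(t(y))=\lfloor f_{j\sigma}(p)(y_1+1)\rfloor-\lfloor f_{j\sigma}(p)y_1\rfloor.
\]
The sum of these numbers over $n$ consecutive values of $y_1$ differs from $nf_{j\sigma}(p)$ by less than $1$. The averaging in \eqref{defF} moves the energy by a bounded distance only. So, for $\zeta\in C_c(\R^N)$,
\[
\lim_{h\to0}h^{N-1}\sum_x\zeta(hx)F(\tau_xw)=f_{j\sigma}(p)\int_{\R^d}\zeta\big((y,p\cdot y)_j\big)\,dy=\varphi(\nu)\int_{\nu^\perp}\zeta\,d\hn.
\]
Thus $w$ is flat with normal $\nu$ and cost at most $\varphi(\nu)$. Proposition \ref{upper} applies, with $\cN$ equal to the whole sphere. This completes the proof of Theorem \ref{main}.\qed

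\section{Examples}\label{secex}

Besides the Euclidean norm, Theorem \ref{main} covers all $\ell^q$ norms with rational $q\ge1$, and all norms given by positive definite quadratic forms with rational coefficients. It also produces new polytopes. For a submodular potential, the density $F((\nu\cdot y)_{y\in\Sigma})$ of \cite{CGL} is linear wherever the order of the numbers $\nu\cdot y$ is fixed. The edges of its Wulff shape are therefore parallel to lattice vectors. This excludes the regular icosahedron in any position, since two of its edges meet at the angle $3\pi/5$, whose squared cosine is irrational. But in its usual position the icosahedron has vertices in $\mathbb Q(\sqrt5)^3$, so by Theorem \ref{main} it is the Wulff shape of a rational potential on $\Z^3$.

Our last example concerns pair interactions. By \cite{CK}, periodic pair interactions of finite range with nonnegative coefficients have a crystalline limit. The sign condition cannot be weakened to coercivity.

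\begin{corollary}\label{pairs}
Let $N\ge3$, and let $\varphi$ be an even anisotropy computable in polynomial time, for instance the Euclidean norm. There are rational coefficients $(c_{xy})_{x,y\in\Z^N}$, periodic and of finite range, such that the functionals
\[
h^{N-1}\sum_{x,y\in\Z^N}c_{xy}\,|\chi_E(hx)-\chi_E(hy)|,
\]
defined on finite unions $E$ of cubes of $h\Z^N$, are bounded below by a fixed positive multiple of the perimeter of $E$ and $\Gamma$-converge in $L^1(\R^N)$ to $\int_{\partial^*E}\varphi(\nu_E)\,d\hn$.
\end{corollary}

\begin{proof}
Let $F$ be the symmetric potential of Theorem \ref{main}. The convergence of \eqref{intro1} to \eqref{intro2} also holds in the whole space, on sets of finite measure. The lower bound follows by exhausting $\R^N$ with balls. The upper bound follows by starting from nonnegative compactly supported functions in the proof of Proposition \ref{upper}.

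We use the standard device of auxiliary spins. Write the two phases as $\pm1$, and let $n:=\#\Sigma$. For $s,\eta\in\{\pm1\}^\Sigma$ with $\eta_0=1$, put
\[
l_\eta(s):=\sum_{y\in\Sigma}\eta_ys_y-(n-1)s_0.
\]
Then $s_0l_\eta(s)$ equals $1$ if $s=\pm\eta$, and is at most $-1$ otherwise. Hence $\max_{\lambda=\pm1}\frac12(s_0+\lambda)l_\eta(s)$ is the characteristic function of $\{s=\pm\eta\}$. Let $\epsilon_\eta:=1$ if $\eta$ is constant and $\epsilon_\eta:=-1$ otherwise. With $\overline F:=1+\max F$, and with one auxiliary spin $\lambda_\eta$ for each $\eta$, set
\[
Q(s,\lambda):=\overline F-\frac12\sum_\eta\big(\overline F-F(\eta)\big)(s_0+\epsilon_\eta\lambda_\eta)\,l_\eta(s).
\]
Then $\min_\lambda Q(s,\lambda)=F(s)$, and each auxiliary spin which is not optimal raises $Q$ by at least $1$. If $s$ is constant, the optimal spins are $\lambda_\eta=s_0$. So $Q$ is a constant plus a quadratic form, and it vanishes when all spins agree. It is therefore a linear combination of absolute values of differences of two spins.

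Take a large integer $L$. For $x\in\Z^N$, place the spin $s_x$ at $Lx$, and place the auxiliary spins of the window $x+\Sigma$ at other sites of the cell $Lx+\{0,\dots,L-1\}^N$. Add up the corresponding functions $Q$, and charge $1$ for each unused site of a cell whose spin differs from $s_x$. This defines an $L$-periodic pair interaction of finite range. Its energy is at least $\sum_xF(\tau_xs)$ plus the number of non-optimal auxiliary or unused spins, with equality when there are none.

A cell is constant unless it contains a non-optimal spin, or $s$ is not constant on $x+\Sigma$. By {\bf(A)}, the energy therefore controls the number of nonconstant cells, and also the perimeter. So, along sequences of bounded scaled energy, $E$ differs by a volume $O(h)$ from the set defined by $s$ on the grid $Lh\Z^N$. After multiplying the coefficients by $L^{N-1}$, the $\Gamma$-limit is that of $J_{Lh}$.
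\end{proof}

\end{document}
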